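\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On circular flows and arithmetic sums]{On circular flows in graphs and arithmetic sums of lattice parallelepipeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An orientation of a graph is called a modulo $(2p+1)$-orientation if the in-degree and the out-degree of each vertex agree modulo $2p+1$. We prove that every $(4p+2)$-edge-connected graph has such an orientation. This improves the bound $6p$ of Lov\'asz, Thomassen, Wu and Zhang. It is best possible for all $p\geq 5$, and so determines the threshold in Jaeger's circular flow problem for these $p$. The proof rests on a covering theorem for arithmetic sums of lattice parallelepipeds, with no loss depending on the dimension. The same method gives new bounds for circular flow numbers, the integer decomposition property for lattice $d$-polytopes with edges of lattice length at least $d$, and the bound $d/2$ for the covering radius of a lattice $d$-polytope with an interior lattice point.
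\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Let $G=(V,E)$ be a finite graph, possibly with loops and parallel edges. For an orientation of $G$, write $d^+(v)$ and $d^-(v)$ for the out-degree and the in-degree of a vertex $v$. Given a positive integer $p$, the orientation is called a {\it modulo $(2p+1)$-orientation} if
$$
d^+(v)\equiv d^-(v)\pmod{2p+1}\quad\mbox{for all }v\in V.
$$
Eulerian graphs have such orientations for every $p$, whilst a graph with a bridge has none. Let $\kappa(p)$ be the least $k$ such that every $k$-edge-connected graph has a modulo $(2p+1)$-orientation. The determination of $\kappa(p)$ is Jaeger's circular flow problem, and it is the main subject of this paper.

Jaeger \cite{Jaeger1984} conjectured that $\kappa(p)\leq 4p$. The case $p=1$ is Tutte's $3$-flow conjecture, and the case $p=2$ implies Tutte's $5$-flow conjecture. Even the finiteness of $\kappa(p)$ remained open for about thirty years, until Thomassen \cite{Thomassen2012} obtained a bound quadratic in $p$. Lov\'asz, Thomassen, Wu and Zhang \cite{LTWZ2013} then showed that $\kappa(p)\leq 6p$, which is the best general bound known to us. In the other direction, Han, Li, Wu and Zhang \cite{HLWZ2018} disproved Jaeger's conjecture by showing that
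\begin{equation}\label{e-lower}
\kappa(p)\geq 4p+1\ \mbox{ for }p\geq 3,\qquad \kappa(p)\geq 4p+2\ \mbox{ for }p\geq 5.
\end{equation}
This left open the value of $\kappa(p)$, and even the asymptotic behaviour of $\kappa(p)/p$.

Our main result concerns orientations with arbitrary prescribed residues.

\begin{thm}\label{thm-orient}
Let $q\geq 2$ be an integer and let $G=(V,E)$ be a graph with $q$ edge-disjoint spanning trees. Suppose that $\beta\colon V\to\Z$ satisfies $\sum_{v}\beta(v)\equiv |E|\pmod q$. Then $G$ has an orientation with $d^+(v)\equiv\beta(v)\pmod q$ for all $v\in V$.
\end{thm}

The number of trees is optimal for every odd $q$ (see Remark \ref{rem-sharp}). For $q=3$ the conclusion was obtained from four trees in \cite{HLL2018}. Since a $2q$-edge-connected graph has $q$ edge-disjoint spanning trees, Theorem \ref{thm-orient} and \eqref{e-lower} yield the following.

\begin{cor}\label{cor-jaeger}
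We have $\kappa(p)\leq 4p+2$ for all $p\geq 1$, and $\kappa(p)=4p+2$ for all $p\geq 5$.
\end{cor}

Next we consider real-valued flows. The {\it circular flow number} $\phi_c(G)$ is the infimum of the numbers $r\geq 2$ for which $G$ carries a flow $f$ with $1\leq |f(e)|\leq r-1$ on every edge (see \cite{GTZ1998} and Section \ref{S2}). A cut is called {\it odd} if it has an odd number of edges.

\begin{thm}\label{thm-flow}
Let $k\geq 3$ be odd. If $G$ has no odd cut with fewer than $k$ edges, then
$$
\phi_c(G)<2+\frac{4}{k-2}.
$$
\end{thm}

Taking $k=3,5,7$ gives
$$
\phi_c(G)<6,\qquad \phi_c(G)<10/3,\qquad \phi_c(G)<14/5
$$
for bridgeless, $4$-edge-connected and $6$-edge-connected graphs, respectively. These should be compared with the bounds $\phi_c\leq 6$ of Seymour \cite{Seymour1981}, $\phi_c\leq 4$ of Jaeger \cite{Jaeger1979} and $\phi_c\leq 3$ of \cite{LTWZ2013}, none of which is used in our proof. The third inequality confirms a conjecture of Li, Thomassen, Wu and Zhang \cite{LiTWZ2018}, who proved $\phi_c<3$ for $8$-edge-connected graphs and predicted it for $6$-edge-connected graphs. The argument also gives the following.

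\begin{cor}\label{cor-odd}
Let $p\geq 1$.
\begin{itemize}
\item[(i)] Every graph with no odd cut of fewer than $4p+3$ edges has a modulo $(2p+1)$-orientation.
\item[(ii)] Every planar graph with no odd cycle of fewer than $4p+3$ edges has a homomorphism to the cycle $C_{2p+1}$.
\end{itemize}
\end{cor}

Both statements were known with $6p+1$ in place of $4p+3$ \cite{LTWZ2013}. Part (ii) was also known with $11$ for $p=2$ and with $17$ for $p=3$ \cite{CranstonLi2020, DvorakPostle2017}. By \eqref{e-lower}, part (i) is optimal for all $p\geq 3$.

The above results are deduced from a theorem on arithmetic sums. Recall that $A+B=\{a+b:\; a\in A,\ b\in B\}$ for $A,B\subset\R^d$. We need one more definition.

\begin{de}
A lattice parallelepiped in $\R^d$ is a set of the form
$$
\left\{z+t_1u_1+\cdots+t_du_d:\; |t_i|\leq 1/2\mbox{ for all }i\right\},
$$
where $u_1,\ldots,u_d\in\Z^d$ are linearly independent and $z\in\R^d$ is arbitrary.
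\end{de}

Clearly $K+\Z^d=\R^d$ for each lattice parallelepiped $K$. It turns out that this property survives averaging.

\begin{thm}\label{thm-sum}
Let $K_1,\ldots,K_n$ be lattice parallelepipeds in $\R^d$ and let $(\alpha_1,\ldots,\alpha_n)$ be a probability vector. Then
$$
\alpha_1K_1+\cdots+\alpha_nK_n+\Z^d=\R^d.
$$
\end{thm}

In the application to graphs, $d=|V|-1$ is unbounded while $n=q$ is fixed, so no loss depending on the dimension can be afforded. Such a loss is also avoided by Feng and Wu \cite{FengWu2021}, who showed that the sum of sufficiently many thick compact sets in $\R^d$ has an interior point, the number of summands being independent of $d$. The core of their proof is an absorption principle: a convex summand assembled from many small pieces hides the difference between a set and its convex hull \cite[Lemma 3.1 and Corollary 3.3]{FengWu2021}. When that summand is a ball, they obtain absorption by expanding squared Euclidean distances \cite[Lemma 3.2]{FengWu2021}, and this is why the dimension disappears.

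Theorem \ref{thm-sum} is an absorption statement for the set $\Z^d$, and we prove it by a similar distance estimate. The main step is to choose the Euclidean structure according to the summands, for which we use the radial isotropic position of Barthe \cite{Barthe1998} and Forster \cite{Forster2002}. For graphs this position corresponds to the maximum entropy distributions on spanning trees used in \cite{AGMOS2017}. Euclidean lattices attached to graphs, and energy minimisation on their cosets, have been studied for other purposes in \cite{BHN1997, BakerShokrieh2013}.

Finally we give two applications to lattice polytopes, that is, convex hulls of finite subsets of $\Z^d$. The {\it lattice length} of an edge is the number of lattice points on it minus one. A lattice polytope $P$ has the {\it integer decomposition property} if, for each $n\geq 1$, every point of $nP\cap\Z^d$ is a sum of $n$ points of $P\cap\Z^d$. Gubeladze \cite{Gubeladze2012} proved this property when all edges have lattice length at least $4d(d+1)$, and Haase and Hofmann \cite{HaaseHofmann2017} lowered the bound to $2d(d+1)$. All general bounds known to us are quadratic in $d$.

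\begin{thm}\label{thm-edges}
Let $P\subset\R^d$ be a $d$-dimensional lattice polytope whose edges all have lattice length at least $d$. Then $P+(P\cap\Z^d)=2P$. Consequently, $P$ has the integer decomposition property.
\end{thm}

The bound $d$ is optimal for the identity, and is within one of optimal for the integer decomposition property (see Remark \ref{rem-edges}).

\begin{thm}\label{thm-radius}
Let $P\subset\R^d$ be a lattice polytope with a lattice point in its interior. Then $\frac d2P+\Z^d=\R^d$.
\end{thm}

In other words, the covering radius of $P$ is at most $d/2$. This sharp bound was conjectured by Codenotti, Santos and Schymura \cite{CSS2022}, who proved it for $d\leq 3$. We do not treat the description of the equality cases which is also part of their conjecture.

Section \ref{S2} collects the facts about graphs that we need, and Section \ref{S3} contains three elementary lemmas. Theorem \ref{thm-sum} is proved in Section \ref{S4}. We deduce Theorem \ref{thm-orient} in Section \ref{S5} and Theorem \ref{thm-flow} in Section \ref{S6}, together with their corollaries. Section \ref{S7} deals with lattice polytopes, and Section \ref{S8} lists some remaining questions.

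\section{Preliminaries on graphs and flows}\label{S2}

Fix a reference orientation of $G=(V,E)$. For an edge $e$ directed from $a$ to $b$, set $u_e=\one_a-\one_b\in\Z^V$. The {\it boundary} of $f\in\R^E$ is
$$
\partial f=\sum_{e\in E}f(e)u_e\in\R^V,
$$
and $f$ is a {\it flow} if $\partial f=0$. The coordinates of $\partial f$ always add up to zero. For the constant function $\one$ we have $\partial\one=d^+-d^-$. We write $\deg=d^++d^-$. For $X\subset V$, let $E(X)$ be the set of edges with both ends in $X$. The edges with exactly one end in $X$ form a {\it cut}, whose size is denoted by $d(X)$. Note that $d(X)\equiv\sum_{v\in X}\deg(v)\pmod 2$.

We will use two classical theorems on spanning trees.

\begin{thm}[Nash-Williams \cite{NashWilliams1961}, Tutte \cite{Tutte1961}]\label{thm-NWT}
Every $2q$-edge-connected graph has $q$ edge-disjoint spanning trees.
\end{thm}

\begin{thm}[Edmonds \cite{Edmonds1971}]\label{thm-Ed}
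Suppose that $c\colon E\to[0,\infty)$ satisfies $\sum_{e\in E(Y)}c(e)\leq |Y|-1$ for every non-empty $Y\subset V$, with equality for $Y=V$. Then $c$ is a convex combination of indicator functions of spanning trees of $G$.
\end{thm}

The next lemma is the usual integrality property of network flows.

\begin{lem}\label{lem-round}
If $f\in[0,1]^E$ and $\partial f\in\Z^V$, then $\partial f=\partial h$ for some $h\in\{0,1\}^E$.
\end{lem}

\begin{proof}
Choose $h\in[0,1]^E$ with $\partial h=\partial f$ so that $F=\{e:\;0<h(e)<1\}$ is as small as possible. As $\partial h$ is integral, no vertex has degree one in $(V,F)$. Hence if $F\neq\emptyset$, it contains a cycle. Adding to $h$ a suitable multiple of the unit flow around this cycle makes $F$ smaller, a contradiction.
\end{proof}

To {\it split off} two edges $av$ and $vb$ is to replace them by one edge $ab$. The following is a special case of a lemma of Zhang \cite{Zhang2002}. We include a short proof.

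\begin{lem}\label{lem-split}
Let $k$ be odd and let $G$ be a loopless graph with no odd cut of fewer than $k$ edges. If $v$ has positive even degree, then two edges at $v$ can be split off so that the new graph has no odd cut of fewer than $k$ edges.
\end{lem}

\begin{proof}
Call $X\subset V\setminus\{v\}$ {\it tight} if $d(X)=k$. For $X\subset V\setminus\{v\}$, splitting off $av$ and $vb$ lowers $d(X)$ by $2$ if $a,b\in X$, and does not change it otherwise. Fix an edge $av$ and suppose that the lemma fails. Then for each other edge $vb$, some tight set contains $a$ and $b$.

Let $X,Y$ be tight sets containing $a$. If $d(X\cap Y)$ were even, then $d(X\setminus Y)$ and $d(Y\setminus X)$ would be odd. Since $av$ joins $X\cap Y$ to $V\setminus(X\cup Y)$, this would give
$$
2k=d(X)+d(Y)\geq d(X\setminus Y)+d(Y\setminus X)+2\geq 2k+2.
$$
So $d(X\cap Y)$ and $d(X\cup Y)$ are both odd. Their sum is at most $d(X)+d(Y)=2k$, hence $X\cup Y$ is tight. It follows that a single tight set $X$ contains all neighbours of $v$. Then $d(X\cup\{v\})=k-\deg(v)$ is odd and less than $k$, a contradiction.
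\end{proof}

\section{Three elementary lemmas}\label{S3}

We begin with the distance estimate behind absorption.

\begin{lem}\label{lem-near}
Let $\langle\cdot,\cdot\rangle$ be any inner product on $\R^d$, with norm $\|\cdot\|$. Let $A\subset\R^d$ and $x\in\R^d$, and suppose that $a$ is a point of $A$ nearest to $x$. Then
$$
\langle x-a,\,a'-a\rangle\leq\tfrac12\|a'-a\|^2\quad\mbox{for all }a'\in A.
$$
\end{lem}

\begin{proof}
Expand the right-hand side of $\|x-a\|^2\leq\|(x-a)-(a'-a)\|^2$.
\end{proof}

\begin{rem}
Suppose that $A$ is bounded and $R=\|x-a\|>0$. Averaging the above inequality over $a'$ gives $\langle x-a,x-z\rangle\geq R^2-\diam(A)^2/2$ for each $z\in\conv(A)$, and so $\|x-z\|\geq R-\diam(A)^2/(2R)$. This is the estimate in \cite[Lemma 3.2]{FengWu2021}. Below we keep the inequalities for the different directions $a'-a$ apart, and assign each of them to its own summand.
\end{rem}

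Let $u_1,\ldots,u_N\in\Z^d$ be column vectors spanning $\R^d$, repetitions being allowed. For $w\in(0,\infty)^N$, define
\begin{equation}\label{e-M}
M(w)=\sum_{i=1}^Nw_iu_iu_i^T,\qquad \ell_i(w)=w_i\,u_i^TM(w)^{-1}u_i.
\end{equation}
The matrix $M(w)$ is positive definite, and
\begin{equation}\label{e-trace}
\sum_{i=1}^N\ell_i(w)=\tr\left(M(w)^{-1}M(w)\right)=d.
\end{equation}

\begin{lem}\label{lem-absorb}
For each $w\in(0,\infty)^N$ and $x\in\R^d$, there exist $a\in\Z^d$ and $\xi\in\R^d$ such that the numbers $t_i=w_i\,u_i^T\xi$ satisfy
$$
x=a+\sum_{i=1}^Nt_iu_i\qquad\mbox{and}\qquad |t_i|\leq\ell_i(w)/2\quad(1\leq i\leq N).
$$
\end{lem}

\begin{proof}
Write $M=M(w)$ and equip $\R^d$ with the inner product $\langle y,z\rangle=y^TM^{-1}z$. Let $a$ be a point of $\Z^d$ nearest to $x$ in the associated norm, and set $\xi=M^{-1}(x-a)$. Then
$$
\sum_{i=1}^Nt_iu_i=M\xi=x-a.
$$
Since $a\pm u_i\in\Z^d$, Lemma \ref{lem-near} gives
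$$
|u_i^T\xi|=|\langle x-a,u_i\rangle|\leq\tfrac12\,u_i^TM^{-1}u_i.
$$
Multiplying by $w_i$ yields $|t_i|\leq\ell_i(w)/2$.
\end{proof}

The last lemma, which is the variational argument of \cite{Barthe1998}, allows us to prescribe the numbers $\ell_i(w)$ approximately.

\begin{lem}\label{lem-weights}
Suppose that $\{1,\ldots,N\}$ is partitioned into sets $B_1,\ldots,B_n$ such that $(u_i)_{i\in B_j}$ is a basis of $\R^d$ for each $j$. Let $(\alpha_1,\ldots,\alpha_n)$ be a probability vector and let $\epsilon>0$. Then there exists $w\in(0,\infty)^N$ such that $|\ell_i(w)-\alpha_j|\leq\epsilon$ for all $j$ and all $i\in B_j$.
\end{lem}

\begin{proof}
For $s\in\R^N$ write $e^s=(e^{s_1},\ldots,e^{s_N})$, and define
$$
F(s)=\log\det M(e^s)-\sum_{j=1}^n\alpha_j\sum_{i\in B_j}s_i.
$$
For each $j$, the matrix $M(e^s)-\sum_{i\in B_j}e^{s_i}u_iu_i^T$ is positive semi-definite. The determinant of $(u_i)_{i\in B_j}$ is a non-zero integer, so
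$$
\det M(e^s)\geq\det\Big(\sum_{i\in B_j}e^{s_i}u_iu_i^T\Big)\geq\prod_{i\in B_j}e^{s_i}.
$$
Taking logarithms and averaging with the weights $\alpha_j$, we see that $F\geq 0$. Hence the smooth function $F(s)+\epsilon(1+\sum_is_i^2)^{1/2}$ tends to infinity as $s\to\infty$, and it attains its minimum at some $s$. At this point, all partial derivatives of $F$ have absolute value at most $\epsilon$. By Jacobi's formula for the derivative of a determinant,
$$
\frac{\partial F}{\partial s_i}(s)=\tr\left(M(e^s)^{-1}e^{s_i}u_iu_i^T\right)-\alpha_j=\ell_i(e^s)-\alpha_j\quad\mbox{for }i\in B_j.
$$
So we may take $w=e^s$.
\end{proof}

\section{Proof of Theorem \ref{thm-sum}}\label{S4}

We choose the inner product by Lemma \ref{lem-weights}, pass to the nearest lattice point by Lemma \ref{lem-absorb}, and remove the error $\epsilon$ by compactness.

\begin{proof}[Proof of Theorem \ref{thm-sum}]
Translating the sets $K_j$ does not affect the conclusion, so we may assume that they are centred at the origin. List their defining vectors as $u_1,\ldots,u_N$, where $N=nd$, so that
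$$
K_j=\Big\{\sum_{i\in B_j}t_iu_i:\;|t_i|\leq 1/2\Big\}
$$
for a partition $B_1,\ldots,B_n$ of $\{1,\ldots,N\}$.

Let $x\in\R^d$. By Lemmas \ref{lem-weights} and \ref{lem-absorb}, for each positive integer $m$ there exist $a^{(m)}\in\Z^d$ and $t^{(m)}\in\R^N$ such that
$$
x=a^{(m)}+\sum_{i=1}^Nt_i^{(m)}u_i,\qquad |t_i^{(m)}|\leq\frac{\alpha_j}{2}+\frac1m\quad\mbox{for }i\in B_j.
$$
Both sequences are bounded. Along a subsequence, $a^{(m)}$ equals a fixed $a\in\Z^d$ and $t^{(m)}$ converges to some $t$. Then $\sum_{i\in B_j}t_iu_i\in\alpha_jK_j$ for each $j$, and therefore $x\in a+\alpha_1K_1+\cdots+\alpha_nK_n$.
\end{proof}

By a linear change of coordinates, Theorem \ref{thm-sum} holds for any lattice of full rank in a finite-dimensional real vector space.

\section{Proof of Theorem \ref{thm-orient}}\label{S5}

We first translate Theorem \ref{thm-sum} into the language of graphs.

\begin{prop}\label{prop-trees}
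Let $c\in\R^E$ be a convex combination of indicator functions of spanning trees of $G=(V,E)$. Suppose that $b\in\R^V$ and $\sum_vb(v)\in\Z$. Then there exists $y\in\R^E$ such that $\partial y-b\in\Z^V$ and $|y(e)|\leq c(e)/2$ for all $e\in E$.
\end{prop}

\begin{proof}
Let $W=\{x\in\R^V:\;\sum_vx(v)=0\}$ and $\Lambda=W\cap\Z^V$. After changing one coordinate of $b$ by an integer, we may assume that $b\in W$. Write $c=\sum_j\alpha_j\one_{T_j}$, where the $T_j$ are spanning trees and $(\alpha_j)$ is a probability vector. For each $j$, the vectors $u_e$ with $e\in T_j$ belong to $\Lambda$ and form a basis of $W$. Applying Theorem \ref{thm-sum} in $W$ to the centred parallelepipeds defined by these bases, we obtain $a\in\Lambda$ and numbers $t_{j,e}\in[-1/2,1/2]$ with
$$
b=a+\sum_j\alpha_j\sum_{e\in T_j}t_{j,e}u_e.
$$
Now take $y(e)=\sum_{j:\,e\in T_j}\alpha_jt_{j,e}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-orient}]
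Let $c$ be the average of the indicator functions of $q$ edge-disjoint spanning trees, so that $c\leq 1/q$. Let $d_0^+$ denote the out-degree in the reference orientation, and set
$$
b=\frac1q\Big(d_0^+-\beta-\frac12\partial\one\Big).
$$
Then $\sum_vb(v)=(|E|-\sum_v\beta(v))/q$ is an integer. By Proposition \ref{prop-trees}, there exists $y$ with $|y|\leq 1/(2q)$ and $\partial y-b\in\Z^V$. Put $f=\frac12\one+qy$. Then $f\in[0,1]^E$ and
$$
\partial f\in d_0^+-\beta+q\Z^V.
$$
By Lemma \ref{lem-round}, $\partial f=\partial h$ for some $h\in\{0,1\}^E$. Reverse the edges $e$ with $h(e)=1$. Reversing $e$ changes the vector of out-degrees by $-u_e$, so the new vector of out-degrees is $d_0^+-\partial h\in\beta+q\Z^V$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-jaeger}]
Let $q=2p+1$ and let $G$ be $(4p+2)$-edge-connected. By Theorem \ref{thm-NWT}, $G$ has $q$ edge-disjoint spanning trees. Take $\beta=(p+1)\deg$. Then $\sum_v\beta(v)=(q+1)|E|\equiv|E|\pmod q$. The orientation given by Theorem \ref{thm-orient} satisfies
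$$
d^+-d^-=2d^+-\deg\equiv q\deg\equiv 0\pmod q.
$$
Hence $\kappa(p)\leq 4p+2$. For $p\geq 5$ the reverse inequality is \eqref{e-lower}.
\end{proof}

\begin{rem}\label{rem-sharp}
The complete graph on $4p$ vertices is the edge-disjoint union of $2p$ Hamiltonian paths. In a modulo $(2p+1)$-orientation of it, $d^+-d^-$ could take only the values $\pm(2p+1)$, each at $2p$ vertices. At least $2p(2p+1)$ edges would then join the two classes, whereas only $4p^2$ do. So for odd $q$, Theorem \ref{thm-orient} fails with $q-1$ trees.
\end{rem}

\section{Odd cuts and the proof of Theorem \ref{thm-flow}}\label{S6}

A graph whose odd cuts are large may still have small even cuts, so Proposition \ref{prop-trees} cannot be applied to it directly. Instead we apply it to a dense subgraph, and treat the rest of the graph by induction.

\begin{prop}\label{prop-odd}
Let $k\geq 3$ be odd, and suppose that $G=(V,E)$ has no odd cut of fewer than $k$ edges. Then there exists $y\in\R^E$ such that $\partial y-\frac12\deg\in\Z^V$ and $|y(e)|<1/k$ for all $e\in E$.
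\end{prop}

\begin{proof}
The statement does not depend on the reference orientation, since we may reverse an edge and change the sign of $y$ on it. We use induction on $|V|+|E|$, the case $E=\emptyset$ being trivial. Deleting a loop or an isolated vertex changes neither the cuts nor the parities of the degrees, so we may assume that there are none.

First suppose that some vertex $v$ has even degree. Split off two edges $av$ and $vb$ as in Lemma \ref{lem-split}, and let $y'$ be given by the induction hypothesis for the new graph. We may assume that the edges concerned are directed as $a\to v$, $v\to b$ and $a\to b$. Give both $av$ and $vb$ the value $y'(ab)$, and keep the other values. Since $u_{av}+u_{vb}=u_{ab}$ and the parities of the degrees are unchanged, the resulting $y$ has the required properties.

Next suppose that all degrees are odd. Then they are all at least $k$, so $|E|\geq k|V|/2$. Hence we can choose a non-empty set $X\subset V$, minimal under inclusion, with
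$$
|E(X)|>\frac k2(|X|-1).
$$
As there are no loops, $|X|\geq 2$. Set $c=(|X|-1)/|E(X)|$, so that $c<2/k$. By minimality, $c|E(Y)|\leq|Y|-1$ for every non-empty $Y\subset X$, and equality holds for $Y=X$. By Theorem \ref{thm-Ed}, the constant function $c$ is a convex combination of indicator functions of spanning trees of $H=(X,E(X))$.

Form $G'$ by deleting $E(X)$ and identifying $X$ to a single vertex $x$. Every cut of $G'$ is a cut of $G$, so the induction hypothesis gives a function $y'$ for $G'$. Regard $y'$ as a function on $E$ vanishing on $E(X)$, and define on $V$
$$
b=\tfrac12\deg-\partial y'.
$$
Then $b(v)\in\Z$ for $v\notin X$. Moreover $\sum_{v\in X}\deg(v)=2|E(X)|+d(X)$, where $d(X)$ is the degree of $x$ in $G'$, and $\sum_{v\in X}\partial y'(v)$ is the boundary of $y'$ at $x$ in $G'$. It follows that $\sum_{v\in X}b(v)\in\Z$. Applying Proposition \ref{prop-trees} to $H$ and the restriction of $b$ to $X$, we obtain $y''$ supported on $E(X)$ with $|y''|\leq c/2<1/k$ and $\partial y''-b\in\Z^V$. Then $y=y'+y''$ has the required properties.
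\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
Let $y$ be given by Proposition \ref{prop-odd}, and choose $0\leq\eta<1/k$ with $|y|\leq\eta$. Put $g=\frac12\one+y$. Since $\frac12\partial\one+\frac12\deg=d^+$, we have $\partial g\in\Z^V$. By Lemma \ref{lem-round}, there exists $h\in\{0,1\}^E$ such that $g-h$ is a flow. On each edge,
$$
\tfrac12-\eta\leq|g(e)-h(e)|\leq\tfrac12+\eta.
$$
Dividing this flow by $\frac12-\eta$, we obtain
$$
\phi_c(G)\leq 1+\frac{1+2\eta}{1-2\eta}=\frac{2}{1-2\eta}<\frac{2k}{k-2}=2+\frac4{k-2}.
$$
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-odd}]
(i) Let $q=2p+1$, and let $y$ be given by Proposition \ref{prop-odd} with $k=2q+1$. Put $f=\frac12\one+qy$. Then $f\in[0,1]^E$, and $\partial f\in\Z^V$ because $q$ is odd. Take $h\in\{0,1\}^E$ with $\partial h=\partial f$, and reverse the edges with $h(e)=1$. In the new orientation, the difference of the out-degree and the in-degree is $\partial\one-2\partial h=-2q\,\partial y$. This belongs to $q\Z^V$, since $2\partial y\in\Z^V$.

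(ii) We may assume that $G$ is connected and embedded in the plane. Each cut of the dual graph corresponds to an edge-disjoint union of cycles of $G$, and if the cut is odd, then so is one of these cycles. By (i), the dual graph has a modulo $q$-orientation. In the corresponding orientation of $G$, the numbers of forward and backward edges along each face boundary agree modulo $q$. The face boundaries generate the integral cycle space, so the same holds along every closed walk. Hence there is a map $V\to\Z/q\Z$ which increases by $1$ along each directed edge. This is a homomorphism to $C_q$.
\end{proof}

\section{Lattice polytopes and the proofs of Theorems \ref{thm-edges} and \ref{thm-radius}}\label{S7}

\subsection{Proof of Theorem \ref{thm-edges}}
Given $y\in P$, we construct a subset of $P$ which is symmetric about $y$ and is an average of as many edges as possible. Theorem \ref{thm-sum}, applied in a suitable subspace, will show that this subset contains a lattice point.

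\begin{proof}[Proof of Theorem \ref{thm-edges}]
We regard an edge $e$ of $P$ as a line segment, and denote its midpoint by $m_e$. Call a set $I$ of edges, possibly empty, {\it independent} if their directions are linearly independent. For such $I$ and a vertex $v$ of $P$, define
$$
Z(I,v)=\frac1d\sum_{e\in I}e+\Big(1-\frac{|I|}d\Big)v.
$$
This set is contained in $P$ and is symmetric about the point
$$
y(I,v)=\frac1d\sum_{e\in I}m_e+\Big(1-\frac{|I|}d\Big)v.
$$

Fix $y\in P$. Since $y(\emptyset,v)=v$, we can write $y$ as a convex combination $\sum_j\alpha_jy(I_j,v_j)$ with all $\alpha_j>0$. Choose one for which $\sum_j\alpha_j|I_j|$ is maximal. By linear programming duality, there is an affine function $\psi$ on $\R^d$ such that each $(I_j,v_j)$ maximises
$$
S(I,v):=|I|-d\,\psi(y(I,v))=\sum_{e\in I}\big(1-\psi(m_e)\big)-(d-|I|)\psi(v)
$$
over all pairs $(I,v)$. Adding a constant to $\psi$, we may assume that $\min_P\psi=0$. Let $v_0$ be a vertex with $\psi(v_0)=0$.

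Call an edge $e$ {\it low} if $\psi(m_e)<1$. Let $U$ be the linear span of the directions of the low edges, and put $A=v_0+U$. We claim that every vertex $v$ with $\psi(v)\leq 1$ lies in $A$. Indeed, if $0<\psi(v)\leq 1$, then $v$ has a neighbour at which $\psi$ is smaller, and the edge joining them is low. Repeating this step, we reach the face $P\cap\{\psi=0\}$, whose graph is connected and consists of low edges. So $v$ is joined to $v_0$ by low edges, which proves the claim. In particular, each edge with $\psi(m_e)\leq 1$ has an endpoint in $A$, and each low edge lies in $A$.

Let $J_j$ be the set of low edges in $I_j$. From $S(I_j,v_j)\geq S(J_j,v_0)$ we see that
$$
\psi(m_e)=1\ \mbox{ for }e\in I_j\setminus J_j,\qquad (d-|I_j|)\psi(v_j)=0.
$$
When $|I_j|=d$ the vertex $v_j$ plays no role, so we may assume that $v_j\in A$ for all $j$. Furthermore, the directions of the edges in $J_j$ span $U$. Otherwise $J_j\cup\{e\}$ would be independent for some low edge $e\notin J_j$, and then $S(J_j\cup\{e\},v_0)>S(I_j,v_j)$.

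In the sum defining $Z(I_j,v_j)$, replace each edge of $I_j\setminus J_j$ by one of its endpoints lying in $A$. This produces a set $Z_j\subset Z(I_j,v_j)\cap A$ which is a translate of $\frac1d\sum_{e\in J_j}e$. Every edge has lattice length at least $d$, so $Z_j-v_0$ contains a lattice parallelepiped of $U$ with respect to $U\cap\Z^d$. By Theorem \ref{thm-sum} (which is trivial if $U=\{0\}$), the set $\sum_j\alpha_jZ_j$ contains a point $x\in\Z^d$. The larger set $\sum_j\alpha_jZ(I_j,v_j)$ lies in $P$ and is symmetric about $y$. Hence $x\in P$ and $2y-x\in P$. This proves that $2P=P+(P\cap\Z^d)$.

Finally, for $n\geq 2$ we have $nP=(n-2)P+2P=(n-1)P+(P\cap\Z^d)$. The integer decomposition property follows by induction on $n$.
\end{proof}

\begin{rem}\label{rem-edges}
For $d\geq 2$, let $P=\{x\in[0,\infty)^{d+1}:\;\sum_ix_i=d-1\}$ and $0<\epsilon<1/d$. The point $(1-\epsilon,\ldots,1-\epsilon,d-2+d\epsilon)$ lies in $2P$, but the integer parts of its coordinates add up to $d-2$. So the identity in Theorem \ref{thm-edges} can fail for edges of lattice length $d-1$.

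For $d\geq 3$, let $Q$ be the simplex with vertices $0,e_1,\ldots,e_{d-1}$ and $(1,\ldots,1,d)$, as in \cite{EwaldWessels1991}. The point $(1,\ldots,1)$ lies in the cone generated by $Q$ but not in $(d-2)Q$, and it is not a sum of two non-zero lattice points of that cone. Hence $(d-2)Q$ does not have the integer decomposition property.
\end{rem}

\subsection{Proof of Theorem \ref{thm-radius}}
Here the weights in Lemma \ref{lem-absorb} are supplied by the interior lattice point.

\begin{proof}[Proof of Theorem \ref{thm-radius}]
We may assume that $0$ is an interior point of $P$. Let $u_1,\ldots,u_N$ be the vertices of $P$, and choose $w\in(0,\infty)^N$ with $\sum_iw_iu_i=0$. Let $\ell_i=\ell_i(w)$ be as in \eqref{e-M}. Given $z\in\R^d$, apply Lemma \ref{lem-absorb} to $x=z-\frac12\sum_i\ell_iu_i$. We obtain $a\in\Z^d$ and $\xi\in\R^d$ such that
$$
z=a+\sum_{i=1}^N\Big(t_i+\frac{\ell_i}2\Big)u_i,\qquad t_i=w_i\,u_i^T\xi,\qquad t_i+\frac{\ell_i}2\geq 0.
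$$
Now $\sum_it_i=(\sum_iw_iu_i)^T\xi=0$, and $\sum_i\ell_i=d$ by \eqref{e-trace}. So the coefficients $t_i+\ell_i/2$ add up to $d/2$, that is, $z\in a+\frac d2P$.
\end{proof}

\section{Final remarks and questions}\label{S8}

The proof of Proposition \ref{prop-trees} can be read in terms of electrical networks. The weights are conductances, $M(w)$ is the weighted Laplacian, and the function $y$ is a limit of electrical currents whose sources have least energy among those congruent to $b$ modulo $1$. No unit of charge can be moved across an edge so as to lower the energy, and this bounds the current through that edge.

If $G$ is connected and edge-transitive, then $c$ may be taken to be the constant $(|V|-1)/|E|$. When $G$ is also bridgeless, the argument of Section \ref{S6} gives
$$
\phi_c(G)\leq\frac{2|E|}{|E|-|V|+1}.
$$
The right-hand side equals $4$ for the complete graph on four vertices and $5$ for the Petersen graph. In both cases this is the exact value.

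Our results do not determine $\kappa(p)$ for $p\leq 4$, and for $p=1$ Corollary \ref{cor-jaeger} only recovers the bound $6$ of \cite{LTWZ2013}. We close with three questions.

\medskip
{\noindent\bf Open Question 1}. Is $\kappa(p)\leq 4p+1$ for $1\leq p\leq 4$? The cases $p=1$ and $p=2$ would imply Tutte's $3$-flow and $5$-flow conjectures, respectively (see \cite{Kochol2001, Jaeger1984}).

\medskip
{\noindent\bf Open Question 2}. Does Theorem \ref{thm-sum} have a counterpart over finite fields? The additive basis conjecture \cite{JLPT1992} asserts that for each prime $q$ there is an $n$, independent of $d$, such that the subset sums of the union of any $n$ bases of $\mathbb F_q^d$ (taken with multiplicity) fill the whole space. Our passage from real to integer coefficients relies on Lemma \ref{lem-round}, which is not available for general bases.

\medskip
{\noindent\bf Open Question 3}. Does every $d$-dimensional lattice polytope with edges of lattice length at least $d-1$ have the integer decomposition property?

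\begin{thebibliography}{99}

\bibitem{AGMOS2017} A. Asadpour, M. X. Goemans, A. Madry, S. Oveis Gharan and A. Saberi, An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. {\it Oper. Res.} 65 (2017), 1043--1061.

\bibitem{BHN1997} R. Bacher, P. de la Harpe and T. Nagnibeda, The lattice of integral flows and the lattice of integral cuts on a finite graph. {\it Bull. Soc. Math. France} 125 (1997), 167--198.

\bibitem{BakerShokrieh2013} M. Baker and F. Shokrieh, Chip-firing games, potential theory on graphs, and spanning trees. {\it J. Combin. Theory Ser. A} 120 (2013), 164--182.

\bibitem{Barthe1998} F. Barthe, On a reverse form of the Brascamp--Lieb inequality. {\it Invent. Math.} 134 (1998), 335--361.

\bibitem{CSS2022} G. Codenotti, F. Santos and M. Schymura, The covering radius and a discrete surface area for non-hollow simplices. {\it Discrete Comput. Geom.} 67 (2022), 65--111.

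\bibitem{CranstonLi2020} D. W. Cranston and J. Li, Circular flows in planar graphs. {\it SIAM J. Discrete Math.} 34 (2020), 497--519.

\bibitem{DvorakPostle2017} Z. Dvo\v{r}\'ak and L. Postle, Density of $5/2$-critical graphs. {\it Combinatorica} 37 (2017), 863--886.

\bibitem{Edmonds1971} J. Edmonds, Matroids and the greedy algorithm. {\it Math. Programming} 1 (1971), 127--136.

\bibitem{EwaldWessels1991} G. Ewald and U. Wessels, On the ampleness of invertible sheaves in complete projective toric varieties. {\it Results Math.} 19 (1991), 275--278.

\bibitem{FengWu2021} D.-J. Feng and Y.-F. Wu, On arithmetic sums of fractal sets in $\R^d$. {\it J. Lond. Math. Soc.} 104 (2021), 35--65.

\bibitem{Forster2002} J. Forster, A linear lower bound on the unbounded error probabilistic communication complexity. {\it J. Comput. System Sci.} 65 (2002), 612--625.

\bibitem{GTZ1998} L. A. Goddyn, M. Tarsi and C.-Q. Zhang, On $(k,d)$-colorings and fractional nowhere-zero flows. {\it J. Graph Theory} 28 (1998), 155--161.

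\bibitem{Gubeladze2012} J. Gubeladze, Convex normality of rational polytopes with long edges. {\it Adv. Math.} 230 (2012), 372--389.

\bibitem{HaaseHofmann2017} C. Haase and J. Hofmann, Convex-normal (pairs of) polytopes. {\it Canad. Math. Bull.} 60 (2017), 510--521.

\bibitem{HLL2018} M. Han, H.-J. Lai and J. Li, Nowhere-zero $3$-flow and $\Z_3$-connectedness in graphs with four edge-disjoint spanning trees. {\it J. Graph Theory} 88 (2018), 577--591.

\bibitem{HLWZ2018} M. Han, J. Li, Y. Wu and C.-Q. Zhang, Counterexamples to Jaeger's circular flow conjecture. {\it J. Combin. Theory Ser. B} 131 (2018), 1--11.

\bibitem{Jaeger1979} F. Jaeger, Flows and generalized coloring theorems in graphs. {\it J. Combin. Theory Ser. B} 26 (1979), 205--216.

\bibitem{Jaeger1984} F. Jaeger, On circular flows in graphs. In {\it Finite and infinite sets (Eger, 1981)}, Colloq. Math. Soc. J\'anos Bolyai 37, North-Holland, 1984, 391--402.

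\bibitem{JLPT1992} F. Jaeger, N. Linial, C. Payan and M. Tarsi, Group connectivity of graphs: a nonhomogeneous analogue of nowhere-zero flow properties. {\it J. Combin. Theory Ser. B} 56 (1992), 165--182.

\bibitem{Kochol2001} M. Kochol, An equivalent version of the $3$-flow conjecture. {\it J. Combin. Theory Ser. B} 83 (2001), 258--261.

\bibitem{LiTWZ2018} J. Li, C. Thomassen, Y. Wu and C.-Q. Zhang, The flow index and strongly connected orientations. {\it European J. Combin.} 70 (2018), 164--177.

\bibitem{LTWZ2013} L. M. Lov\'asz, C. Thomassen, Y. Wu and C.-Q. Zhang, Nowhere-zero $3$-flows and modulo $k$-orientations. {\it J. Combin. Theory Ser. B} 103 (2013), 587--598.

\bibitem{NashWilliams1961} C. St. J. A. Nash-Williams, Edge-disjoint spanning trees of finite graphs. {\it J. London Math. Soc.} 36 (1961), 445--450.

\bibitem{Seymour1981} P. D. Seymour, Nowhere-zero $6$-flows. {\it J. Combin. Theory Ser. B} 30 (1981), 130--135.

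\bibitem{Thomassen2012} C. Thomassen, The weak $3$-flow conjecture and the weak circular flow conjecture. {\it J. Combin. Theory Ser. B} 102 (2012), 521--529.

\bibitem{Tutte1961} W. T. Tutte, On the problem of decomposing a graph into $n$ connected factors. {\it J. London Math. Soc.} 36 (1961), 221--230.

\bibitem{Zhang2002} C.-Q. Zhang, Circular flows of nearly Eulerian graphs and vertex-splitting. {\it J. Graph Theory} 40 (2002), 147--161.

\end{thebibliography}

\end{document}
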